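# Tight memory–sample tradeoffs for entropy estimation, uniformity testing and closeness testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, how many samples a one-pass algorithm with $m$ bits of memory needs for three basic problems on a domain of size $k$. Estimating entropy to within $\varepsilon$ takes $\tilde\Theta(k/(m\varepsilon^2)+k/\varepsilon+1/\varepsilon^2)$ samples. Up to polylogarithmic factors, this proves the conjecture of Aliakbarpour, McGregor, Nelson and Waingarten that small-space algorithms need $k/\varepsilon^2$ samples. We also show that the known streaming testers for uniformity and closeness are optimal up to such factors in all parameter regimes, answering a question of Canonne and Yang. All three lower bounds follow from one inequality, obtained by applying the dyadic variance accounting of Lebeda and Tětek to the time axis of the stream.

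## 1. Introduction

An algorithm reads $N$ independent samples, once each, and keeps $m$ bits between samples. It must succeed with probability $2/3$ at one of the following tasks, for unknown distributions on $[k]$.

- **Entropy:** estimate $H(p)=\sum_i p_i\ln(1/p_i)$ to within $\pm\varepsilon$.
- **Uniformity:** decide whether $p$ is uniform or $\varepsilon$-far from uniform in total variation.
- **Closeness:** decide whether $p=p'$ or they are $\varepsilon$-far. At each step the algorithm chooses which of the two to sample.

Let $N_{\rm ent},N_{\rm unif},N_{\rm close}$ be the least possible $N$. Our lower bounds allow arbitrary time-dependent updates and a free read-only random string.

Throughout, $k$ exceeds an absolute constant, $\varepsilon\le1/100$, and
$$\ell=\lceil2+\ln k\rceil,\qquad \Lambda=\ln(k/\varepsilon),\qquad m\ge C_0\Lambda$$
for a large constant $C_0$. A word is $O(\Lambda)$ bits. The symbols $\lesssim,\gtrsim$ hide absolute constants, and tildes hide powers of $\Lambda$.

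### Best previous results

**Entropy.** With unlimited memory, the sample complexity is [VV, JVHW, WY]
$$\Theta\left(\frac{k}{\varepsilon\log k}+\frac{\log^2k}{\varepsilon^2}\right).\tag{1}$$
With $O(1)$ words, Acharya et al. [ABIS] used $O(k\varepsilon^{-3}\log^2(1/\varepsilon))$ samples and asked how much space a sample-optimal algorithm needs. Aliakbarpour et al. [AMNW] improved the bound to $O(k\varepsilon^{-2}\log^4(1/\varepsilon))$. They conjectured that it is optimal up to $\mathrm{polylog}(1/\varepsilon)$ factors. To my knowledge, no lower bound exceeding (1) was known for $m\ge C_0\Lambda$.

**Testing.** With unlimited memory, uniformity takes $\Theta(\sqrt k/\varepsilon^2)$ samples, and closeness takes $\Theta(k^{2/3}/\varepsilon^{4/3}+\sqrt k/\varepsilon^2)$ [Pan, CDVV]. Diakonikolas et al. [DGKR] and Canonne and Yang [CY, Theorems 1–3] proved the upper bounds on $N_{\rm unif}$ and $N_{\rm close}$ displayed in Corollary 3 below.

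The memory-dependent lower bounds for both problems come from [DGKR]. They are $\Omega(k/(m\varepsilon^2))$ in general, and $\Omega(k\log k/(m\varepsilon^4))$ when $m=\tilde\Omega(k^{0.34}\varepsilon^{-8/3}+k^{0.1}\varepsilon^{-4})$. Closing the gaps is the first open problem in [CY].

For constant $\varepsilon$, Andoni et al. [AMN] proved that closeness needs $\tilde\Omega(k^2/N^2)$ communication when each distribution is held by its own player. That result does not cover freely interleaved streams.

### New results

**Theorem 1 (lower bounds).**

(a) $N_{\rm ent}\gtrsim \dfrac{k}{m\varepsilon^2\log^6k}$.

(b) $N_{\rm unif}\gtrsim\Lambda^{-6}\min\left\{\dfrac{k}{\sqrt m\,\varepsilon^2},\dfrac{k}{m\varepsilon^4}\right\}$.

(c) $N_{\rm close}\gtrsim\Lambda^{-6}\dfrac{k}{\sqrt m\,\varepsilon^2}$. If $m\ge\varepsilon^{-4}$, the factor $\Lambda^{-6}$ improves to $1/\log k$.

**Theorem 2 (entropy algorithms).**

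(a) For $1\le s\le k$, entropy can be estimated with $O(s)$ words and
$$O\left(\frac{k\log^2(1/\varepsilon)}{s\varepsilon^2}+\frac k\varepsilon+\frac{\log^2(2s)}{\varepsilon^2}\right)\text{ samples.}$$

(b) With $O(1)$ words, $O(k/\varepsilon^2)$ samples suffice.

(c) For fixed $\varepsilon$ and $k\to\infty$, $O(1)$ words and $o(k)$ samples suffice.

Together with the results quoted above, these determine all three tradeoffs.

**Corollary 3.**
$$N_{\rm ent}=\tilde\Theta\left(\frac{k}{m\varepsilon^2}+\frac k\varepsilon+\frac1{\varepsilon^2}\right),$$
$$N_{\rm unif}=\tilde\Theta\left(\min\left\{\frac{k}{\sqrt m\,\varepsilon^2},\frac{k}{m\varepsilon^4}\right\}+\frac{\sqrt k}{\varepsilon^2}\right),$$
$$N_{\rm close}=\tilde\Theta\left(\frac{k}{\sqrt m\,\varepsilon^2}+\frac{k^{2/3}}{\varepsilon^{4/3}}+\frac{\sqrt k}{\varepsilon^2}\right).$$

The improvements are polynomial, as these examples show (logarithms omitted).

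| Problem | Parameters | Previous lower bound | New, tight bound |
|---|---|---|---|
| Entropy | $\varepsilon=k^{-1/2}$, $m=\mathrm{polylog}\,k$ | $k^{3/2}$ | $k^2$ |
| Uniformity | $\varepsilon=k^{-1/8}$, $m=\sqrt k$ | $k^{3/4}$ | $k$ |
| Closeness | $\varepsilon$ constant, $m=k^{1/3}$ | $k^{2/3}$ | $k^{5/6}$ |

On the question of [ABIS], coming within polylogarithmic factors of (1) takes $\tilde\Theta(\min\{k,1/\varepsilon\})$ bits.

The conjecture of [AMNW] always holds up to a factor $O(\Lambda^7)$. It therefore holds exactly as worded whenever $\varepsilon\le\exp(-\log^ck)$, for any fixed $c>0$. Theorem 2(c) shows that the literal wording fails for fixed $\varepsilon$, so some loss depending on $k$ is unavoidable.

### The idea

Lebeda and Tětek [LT] test identity in Kolmogorov distance by splitting a discrepancy over dyadic intervals. Level $j$ has $2^j$ intervals, but each has probability, and hence variance, about $2^{-j}$. Treating every interval separately therefore costs the same at each level.

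We apply this accounting to dyadic intervals of *time*. The evidence in our hard instances consists of repeated occurrences of a symbol, and we charge each repetition to the smallest dyadic interval containing it. Suppose each symbol occurs about once. An algorithm can carry $m$ bits across the midpoint of each of the $2^j$ intervals at level $j$. However, a given symbol occurs in the second half of such an interval with probability only about $2^{-j}$. Each level thus yields $\tilde O(m)$ units of information, about as much as watching $m$ fixed symbols.

Our algorithm applies the same accounting to dyadic ranges of waiting times. Other multiscale arguments for streaming lower bounds appear in [LZ, BZ].

## 2. The dyadic inequality

For a random variable $W$, write $\|W\|_j=(\mathbb E|W|^j)^{1/j}$. If $r$ is binomial with mean at most $b$, then
$$\mathbb Ee^{\theta r}\le e^{2b\theta}\quad(0\le\theta\le1),\qquad \|r\|_j\le2b+j\quad(j\in\mathbb N).\tag{2}$$
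The second bound follows from the first and $(r-2b)_+^j\le j!\,e^{r-2b}$.

We start with a variant of the entropic level-one inequality [IMR].

**Lemma 4.** Let $W_1,\dots,W_n$, with $n\le k$, be independent and mean zero, with $\|W_i\|_\ell\le K$. If the random variable $M$ takes at most $e^w$ values, where $w\ge1$, then
$$\sum_i\mathbb E\big(\mathbb E[W_i\mid M]\big)^2\le32K^2w.$$

*Proof.* Write $W_i=W_i'+W_i''$, where the two terms are the centered versions of $W_i\mathbf 1_{|W_i|\le eK}$ and $W_i\mathbf 1_{|W_i|>eK}$. Pinsker's inequality gives
$$\mathbb E(\mathbb E[W_i'\mid M])^2\le2e^2K^2I(W_i;M).$$
By independence, $\sum_iI(W_i;M)\le H(M)\le w$. Also $\mathbb E(W_i'')^2\le K^\ell/(eK)^{\ell-2}\le K^2/k$. The sum is therefore at most $4e^2K^2w+2K^2\le32K^2w$. ∎

A *program* reads an $n\times T$ matrix $X$ over $\{0,\pm1\}$ one column at a time, where $n\le k$. It is deterministic, has a fixed initial state, and has at most $e^w$ states at each time. Let $X_i$ denote row $i$, and let $M$ denote the final state.

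In this section $T=2^d$ and the entries are i.i.d. with law $Q$. Call a function $h$ of one row *pure* if $\mathbb E[h(x)\mid x_t]=0$ for every $t$. For a dyadic interval $I\subseteq[T]$, put $h_I=\mathbb E[h\mid x_I]$. If $I$ has left and right halves $I^-$ and $I^+$, define
$$g_I(x,y)=h_I(x,y)-h_{I^-}(x)-h_{I^+}(y),\qquad v_I=\mathbb E_y\|g_I(\cdot,y)\|_\ell^2.$$
Here $x$ and $y$ are the parts of a row in $I^-$ and $I^+$. Level $j$ consists of the $2^j$ dyadic intervals of length $T/2^j$.

**Theorem 5.** For every program and every pure $h$,
$$\Big\|\mathbb E\Big[\sum_ih(X_i)\,\Big|\,M\Big]\Big\|_2\le\sum_{j=0}^{d-1}\Big(32w\sum_{I\text{ in level }j}v_I\Big)^{1/2}.$$

*Proof.* Purity gives $h_{\{t\}}=0$ for every $t$, so $h=\sum_Ig_I$ by telescoping. Since $\mathbb Eh=0$, each $g_I$ has mean zero in either argument when the other is fixed. Let $G_I=\sum_ig_I(X_{i,I^-},X_{i,I^+})$. By the triangle inequality, it suffices to bound $\|\mathbb E[\sum_IG_I\mid M]\|_2$ for the intervals of one level.

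Let $A_I$ and $B_I$ be the states at the start and the midpoint of $I$. Let $\mathcal F$ be generated by all the $B_I$ and all the columns in right halves at this level. Then $\mathcal F$ determines every $A_I$, and also $M$.

Fixing $\mathcal F$ imposes a separate constraint on each left half: it must drive the program from $A_I$ to $B_I$. So the law of that half given $\mathcal F$ equals its law given $(A_I,B_I)$. Hence
$$\Gamma_I:=\mathbb E[G_I\mid\mathcal F]=\sum_i\phi_{I,i}(X_{i,I^+}),\qquad \phi_{I,i}(y)=\mathbb E[g_I(X_{i,I^-},y)\mid A_I,B_I].$$

Condition on all columns before $I^+$. This fixes the functions $\phi_{I,i}$, and it fixes $\Gamma_{I'}$ for every earlier interval $I'$. The terms of $\Gamma_I$ are then independent with mean zero. Consequently the $\Gamma_I$ are orthogonal, and
$$\mathbb E\Gamma_I^2=\mathbb E_y\sum_i\mathbb E\,\phi_{I,i}(y)^2.$$

For fixed $y$, condition on $A_I$, which is independent of the columns in $I^-$. Apply Lemma 4 to the variables $g_I(X_{i,I^-},y)$ and the message $B_I$. This gives $\mathbb E\Gamma_I^2\le32wv_I$. Finally, Jensen's inequality gives
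$$\Big\|\mathbb E\Big[\sum_IG_I\,\Big|\,M\Big]\Big\|_2^2\le\Big\|\sum_I\Gamma_I\Big\|_2^2\le32w\sum_Iv_I.\qquad∎$$

The next proof is the accounting of [LT]: $2^j$ intervals, each with variance of order $2^{-j}$.

**Corollary 6.** If also $T\le k$ and $Q(\{\pm1\})\le1/T$, then
$$\Big\|\mathbb E\Big[\sum_ih(X_i)\,\Big|\,M\Big]\Big\|_2\lesssim\ell\sqrt w\,\|h\|_\ell.$$

*Proof.* Let $I$ be in level $j$, and put $\kappa(y)=\|g_I(\cdot,y)\|_\ell$. Then $\|\kappa\|_\ell=\|g_I\|_\ell\le3\|h\|_\ell$. The vector $y$ is nonzero with probability at most $\pi=2^{-j-1}\in[1/k,1/2]$. By Hölder's inequality and $\pi^{-2/\ell}\le e^2$,
$$\mathbb E[\kappa^2\mathbf 1_{y\ne0}]\le\pi^{1-2/\ell}\|\kappa\|_\ell^2\le9e^2\pi\|h\|_\ell^2.$$
Since $\mathbb E_yg_I(x,y)=0$ and $\Pr[y=0]\ge1/2$, Minkowski's inequality gives $\kappa(0)\le2\mathbb E[\kappa\mathbf 1_{y\ne0}]$. Thus $v_I\lesssim2^{-j}\|h\|_\ell^2$. Each of the $d\lesssim\ell$ levels therefore contributes $O(\sqrt w\|h\|_\ell)$. ∎

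## 3. From streams to matrices

Suppose the entries of $X$ are independent, and those in row $i$ have law $\nu_i$. Call a column *useful* if it has exactly one nonzero entry. Its position and sign $(i,\sigma)$ then have probability proportional to $\nu_i(\sigma)/\nu_i(0)$. Successive useful columns give independent samples.

A program can simulate a streaming algorithm on these samples by storing the algorithm's state and a counter. In proving Theorem 1 we may assume $N\le k/\varepsilon^2$, so $w=O(m)$. We will bound differences in acceptance probability for every deterministic program. Averaging over the random string extends these bounds to randomized algorithms.

Define
$$\mu_\theta(0)=1-\frac1n,\qquad\mu_\theta(\pm1)=\frac{1\pm\theta}{2n}.$$
If $\nu_i=\mu_{az_i}$ with $z\in\{\pm1\}^n$, the samples follow Paninski's distribution [Pan]
$$p_{a,z}(i,\sigma)=\frac{1+az_i\sigma}{2n}.$$
A column is then useful with probability at least $1/e$. By Markov's inequality, $300N$ columns supply $N$ samples except with probability $0.01$.

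For a sign $z$ and an interval $I$, let
$$\lambda^I_z(x)=\prod_{t\in I}(1+azx_t).$$
This is the likelihood ratio of $\mu_{az}$ to $\mu_0$ on $I$.

## 4. Uniformity: proof of Theorem 1(b)

Let $n=\lfloor k/2\rfloor$ and $a=4\varepsilon$. Each $p_{a,z}$ is $2\varepsilon$-far from uniform, so a tester distinguishes it from uniform. For odd $k$, first replace each sample by the spare symbol with probability $1/k$.

Choose a power of two $T\in[300N,600N)$ and put $b=T/n$. There are three cases.

**Case 1: $a\ell>1$.** The bound of [DGKR] suffices here, and we recall its proof. Take $Z$ uniform. Consider the KL divergence between the laws of the state $M_t$ under $p_{a,Z}$ and under the uniform distribution. By data processing, the chain rule and $\mathrm{KL}\le\chi^2$, one step increases it by at most
$$\frac{a^2}n\sum_i\mathbb E(\mathbb E[Z_i\mid M_t])^2\lesssim\frac{a^2m}n,$$
using Lemma 4. Hence $N\gtrsim k/(ma^2)\ge k/(ma^4\ell^2)$.

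**Case 2: $b\ell a^2>1$.** Then $N\gtrsim k/(\varepsilon^2\ell)$, which is enough.

**Case 3: $a\ell\le1$ and $b\ell a^2\le1$.** Take $Q=\mu_0$ and $h=\mathbb E_z\lambda_z^{[T]}-1$, where $z$ is a uniform sign. This $h$ is pure, and
$$g_I(x,y)=\mathbb E_z\big[(\lambda_z^{I^-}(x)-1)(\lambda_z^{I^+}(y)-1)\big].$$

Bonami's inequality [OD, Chapter 9] states that $\|f\|_\ell^2\le\sum_S(\ell-1)^{|S|}\hat f(S)^2$ for any function $f$ of uniform signs. Condition on the support of $x$, and let $r$ be its size. The conditional squared $\ell$-norm of $\lambda_z^{I^-}-1$ is then at most
$$(1+\ell a^2)^r-1\le\ell a^2re^{\ell a^2r}.$$
By Cauchy–Schwarz, (2) and the assumptions of this case,
$$\|\lambda_z^{I^-}-1\|_\ell^2\le\ell a^2\|r\|_\ell\,\|e^{\ell a^2r}\|_\ell\le e^2\ell a^2(2b+\ell).$$
Also,
$$\mathbb E(\lambda_z^{I^+}-1)^2=(1+a^2/n)^{|I^+|}-1\le2a^2|I^+|/n.$$
By Minkowski's and Jensen's inequalities, $v_I$ is at most the product of these two bounds. Each level thus has $\sum_Iv_I\lesssim a^4\ell b(b+\ell)$. So the right side of Theorem 5 is a number
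$$F\lesssim\Lambda a^2\sqrt{m\ell b(b+\ell)}.$$

Now draw a uniformly random set $S$ of $j$ rows. Sample these rows independently from $\mathbb E_z\mu_{az}^{\otimes T}$, and the others from $Q^{\otimes T}$. Let $f$ be the acceptance indicator and $\alpha_j$ its expectation. Switching one more row $i$ multiplies the density by $1+h(X_i)$, so
$$\alpha_{j+1}-\alpha_j=\frac1{n-j}\,\mathbb E\Big[f\sum_{i\notin S}h(X_i)\Big].$$
Fixing $S$ and its rows leaves a program on the other rows. Theorem 5 therefore gives $|\alpha_{j+1}-\alpha_j|\le F/(n-j)$.

Correctness requires $1/4\le|\alpha_n-\alpha_0|\le F(1+\ln n)$. Thus
$$b(b+\Lambda)\gtrsim\frac1{m\varepsilon^4\Lambda^5}.$$
Considering $b\ge\Lambda$ and $b<\Lambda$ separately, and using $N\gtrsim kb$, proves the claim. ∎

## 5. Closeness: proof of Theorem 1(c)

A closeness tester can test uniformity by simulating $p'$. So part (b) covers $m<\varepsilon^{-4}$. For $m\ge\varepsilon^{-4}$ it suffices to prove
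$$N\gtrsim\min\left\{k,\frac{k}{\sqrt m\,\varepsilon^2\ell}\right\}.\tag{3}$$
We use heavy and light symbols, as in [CDVV, DK].

**The instance.** Let $n=k$ and $a=12\varepsilon$. Choose a power of two $T\in[C_1N,2C_1N)$, where $C_1$ is a large constant. We may assume $b=T/k\le1/4$, since otherwise (3) holds.

Each row is independently *heavy* with probability $b$, and otherwise *light*. A heavy row has i.i.d. entries with law $Q$, where $Q(\pm1)=1/(2T)$. Under the null hypothesis, a light row has law $P^0=\mu_0^{\otimes T}$. Under the alternative it has its own uniform sign $z_i$, and its law is $P^1=\mathbb E_z\mu_{az}^{\otimes T}$.

Given the types and signs, useful columns have weights
$$\omega_\sigma(i)=\frac1{2(T-1)}\ \text{(heavy)},\qquad\omega_\sigma(i)=\frac{1+az_i\sigma}{2(k-1)}\ \text{(light)},$$
with $a$ replaced by $0$ under the null. Put $W_\sigma=\sum_i\omega_\sigma(i)$, $p=\omega_+/W_+$ and $p'=\omega_-/W_-$. The program answers each sample request with the next useful column of the appropriate sign.

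By Chebyshev's inequality, with probability at least $0.99$ there are at most $2T\le k/2$ heavy rows and $|\sum_{i\text{ light}}z_i|\le k/8$. On this event $1/8\le W_\sigma\le2$. A column is then useful with sign $\sigma$ with probability at least
$$W_\sigma(1-1/T)^{2T}(1-1/k)^k\ge2^{-9}.$$
For large $C_1$, all requests are answered except with probability $0.01$.

Under the null, $p=p'$. Under the alternative, on the same event,
$$W_+\sum_i|p_i-p'_i|\ge\sum_i|\omega_+(i)-\omega_-(i)|-|W_+-W_-|\ge\frac{3a}8.$$
The total variation distance is then at least $3a/32>\varepsilon$. So the program's acceptance probabilities under the two hypotheses differ by at least $1/4$.

**The bound.** Let $h=(P^1-P^0)/Q^{\otimes T}$. It is pure, because $P^0$ and $P^1$ have the same one-entry marginals. On a row with $r$ nonzero entries,
$$h=b^r\left(\frac{1-1/k}{1-1/T}\right)^{T-r}\big(\mathbb E_z\lambda_z^{[T]}-1\big).$$
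The middle factor is at most $4$. The last factor vanishes for $r\le1$, and otherwise has absolute value at most $a^22^r$. Hence $|h|\le16a^2b^2$.

Let $\alpha(s)$ be the acceptance probability when light rows have law $(1-s)P^0+sP^1$, and let $f$ be the acceptance indicator. Differentiating the product measure row by row gives
$$\alpha'(s)=\frac{1-b}b\,\mathbb E_s\Big[f\sum_{i\text{ heavy}}h(X_i)\Big].$$
Condition on the set of heavy rows and on all the light rows. Corollary 6 gives $|\alpha'(s)|\lesssim\ell\sqrt m\,a^2b$. Since $|\alpha(1)-\alpha(0)|\ge1/4$, (3) follows. ∎

## 6. Entropy: proof of Theorem 1(a)

Let $n$ be the power of two in $(k/4,k/2]$. We compare $p_{a,Z}$ at two nearby nonzero values of $a$, with $Z$ uniform.

The main step shows that a block of $n$ columns adds only $\tilde O(m)$ Fisher information about $a$. This holds even for an observer who knows $Z$. To reach a product distribution we reveal some rows, in the spirit of the common-randomness reduction of [HLPS].

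**Lemma 7.** Let $0<a\le1/(6\ell)$, and let $Z$ be uniform on $\{\pm1\}^n$. Let $Y$ be a state, taking at most $e^w$ values, with any joint law with $Z$. Given $(Z,Y)$, draw an $n\times n$ matrix $X$ with independent entries $X_{it}\sim\mu_{aZ_i}$. Run a program on $X$ from state $Y$, ending in state $Y'$. Write $\Pi_a(y'\mid z,y)$ for the transition probability. Then
$$\mathbb E\big(\partial_a\ln\Pi_a(Y'\mid Z,Y)\big)^2\lesssim w\ell^4.$$

*Proof.* **Step 1: reveal rows.** Write
$$\mu_{az}=(1-a/n)\,Q+(a/n)\,\delta_z,\qquad Q(\pm1)=\frac{1-a}{2(n-a)}\le\frac1{2n},$$
where $\delta_z$ is the point mass at $z$. Generate every entry from this mixture. Let $U$ be the set of rows in which all entries used $Q$. A row belongs to $U$ with probability $\gamma=(1-a/n)^n\ge1/2$, independently of $(Z,Y)$.

Let $h(x)=\big(\partial_a\mu_a^{\otimes n}(x)\big)/Q^{\otimes n}(x)$. Differentiating row by row, and using the symmetry of $Q$, gives
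$$\partial_a\Pi_a(y'\mid z,y)=\gamma^{-1}\,\mathbb E\Big[\mathbf 1_{Y'=y'}\sum_{i\in U}h(z_iX_i)\,\Big|\,Z=z,Y=y\Big].$$
Dividing by $\Pi_a$, we obtain
$$\partial_a\ln\Pi_a(Y'\mid Z,Y)=\gamma^{-1}\,\mathbb E\Big[\sum_{i\in U}h(Z_iX_i)\,\Big|\,Z,Y,Y'\Big].\tag{4}$$

Conditioning on more variables can only increase the second moment in (4). So fix $U$ and $(Z_i,X_i)_{i\notin U}$ for the rest of the proof. Then:

- $Z_U$ is uniform;
- $X_U$ has i.i.d. entries with law $Q$ and is independent of $(Z_U,Y)$;
- $Y'$ is a function of $(Y,X_U)$.

By the product rule, under $Q^{\otimes n}$ we have
$$\mathbb E[h\mid x_t]=\frac{\partial_a\mu_a(x_t)}{Q(x_t)}=cx_t,\qquad c=\frac{n-a}{n(1-a)}\le2.$$
Hence $h=h^\circ+c\sum_tx_t$, where $h^\circ$ is pure. We bound the two parts separately.

**Step 2: the pure part.** On a row with $r$ nonzero entries,
$$\frac{\mu_a^{\otimes n}}{Q^{\otimes n}}\le\Big(\frac{1+a}{1-a}\Big)^r\le e^{3ar},\qquad|\partial_a\ln\mu_a^{\otimes n}|\le2r.$$
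So $|h^\circ|\le4re^{3ar}$. Since $6a\ell\le1$, (2) gives
$$\|h^\circ\|_\ell\le4\|r\|_{2\ell}\|e^{3ar}\|_{2\ell}\lesssim\ell.$$
Given $(Z,Y)$, the matrix $(Z_iX_{it})_{i\in U}$ has i.i.d. entries with law $Q$. By Corollary 6, this part has second moment $O(w\ell^4)$.

**Step 3: the linear part.** Let $S_i=\sum_tX_{it}$ for $i\in U$, and let $V=\mathbb E[S\mid Y,Y']$. Given $Y$, the vector $Z_U$ is independent of $(S,Y')$. The linear part of (4) is therefore $(c/\gamma)\langle Z_U,V\rangle$, and
$$\mathbb E\langle Z_U,V\rangle^2=\mathbb E\,Z_U^\top D_YZ_U,\qquad D_y=\mathbb E[VV^\top\mid Y=y].$$
Jensen's inequality gives $0\preceq D_y\preceq\mathbb ESS^\top\preceq\mathrm{Id}$. Lemma 4 and (2) give $\operatorname{tr}D_y\lesssim w\ell^2$.

Fix $y$ and let $\xi\sim\mathcal N(0,D_y/2)$. For a uniform sign vector $z$,
$$\mathbb E_ze^{z^\top D_yz/4}=\mathbb E_\xi\mathbb E_ze^{\langle\xi,z\rangle}\le\mathbb E_\xi e^{|\xi|^2/2}=\det(\mathrm{Id}-D_y/2)^{-1/2}\le e^{\operatorname{tr}D_y/2}.$$
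Summing over the at most $e^w$ values of $y$ gives
$$\mathbb E\exp\big(Z_U^\top D_YZ_U/4-\operatorname{tr}D_Y/2\big)\le e^w.$$
By Jensen's inequality, $\mathbb E\,Z_U^\top D_YZ_U\le4w+2\mathbb E\operatorname{tr}D_Y\lesssim w\ell^2$. ∎

*Proof of Theorem 1(a).* Let $c_0$ be a small constant. If $m\varepsilon^2\ell^6\ge c_0$, then
$$\frac k{m\varepsilon^2\ell^6}\lesssim\frac k{\sqrt m\,\varepsilon\ell^3}\le\frac k{\varepsilon\ell},$$
and (1) suffices. So assume $m\varepsilon^2\ell^6<c_0$.

Put $a_0=1/(12\ell)$ and $a_1=a_0+36\ell\varepsilon$. For small $c_0$ we have $a_1\le1/(6\ell)$. The entropy of $p_{a,z}$ does not depend on $z$, and its derivative in $a$ is $-\operatorname{artanh}a\le-a$. The entropies at $a_0$ and $a_1$ thus differ by at least $a_0(a_1-a_0)=3\varepsilon$.

Thresholding the estimate gives a program on $B=\lceil300N/n\rceil$ blocks of $n$ columns. Its acceptance probability $\alpha(a)$ satisfies $|\alpha(a_1)-\alpha(a_0)|\ge1/4$.

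Let $Y_j$ be the state after block $j$. The law of $(Z,Y_1,\dots,Y_B)$ is
$$2^{-n}\prod_{j=1}^B\Pi^{(j)}_a(y_j\mid z,y_{j-1}).$$
Its support is finite and does not depend on $a$. Its logarithmic derivative in $a$ is a sum of $B$ martingale differences, each with second moment $O(m\ell^4)$ by Lemma 7. By Cauchy–Schwarz, $|\alpha'(a)|\lesssim\sqrt{Bm\ell^4}$ on $[a_0,a_1]$.

Integrating gives $B\gtrsim1/(m\varepsilon^2\ell^6)$. For small $c_0$ this forces $B\ge2$. Hence
$$N\ge\frac{(B-1)n}{300}\gtrsim\frac k{m\varepsilon^2\ell^6}.\qquad∎$$

## 7. Entropy algorithms: proof of Theorem 2

Let $u_j=\sum_ip_i(1-p_i)^j$. Expanding the logarithm gives the known identity [Zh, MS]
$$H(p)=\sum_{j\ge1}\frac{u_j}j.$$
From $x(1-x)^j\le1/j$ and $x^2(1-x)^j\le1/j^2$ on $[0,1]$, we get
$$u_j\le\min\{1,k/j\},\qquad\sum_ip_i^2(1-p_i)^j\le\frac{\min\{1,k/j\}}j.\tag{5}$$
In particular, the terms with $j\ge8k/\varepsilon$ contribute at most $\varepsilon/4$. All sums below have $\mathrm{poly}(k/\varepsilon)$ terms, so $O(\Lambda)$-bit arithmetic makes rounding errors negligible.

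### Part (a)

For each power of two $t\le8k/\varepsilon$, we estimate $H_t=\sum_{t\le j<2t}u_j/j$ from fresh samples.

A *probe* stores $s_t=\min\{s,t\}$ samples and then reads $2t$ more. Let $\hat u_j$ be the fraction of stored samples whose value does not occur among the first $j$ further samples. The probe returns $\sum_{t\le j<2t}\hat u_j/j$. It is unbiased, and it uses $O(s)$ words and at most $3t$ samples.

Given the further samples, $\hat u_j$ is an average of $s_t$ independent indicators. Their mean is $\sum_ip_i\mathbf 1[i\text{ unseen}]$. The events "$i$ unseen" are negatively correlated, because $1-p_i-p_{i'}\le(1-p_i)(1-p_{i'})$. By the law of total variance and (5),
$$\operatorname{Var}\hat u_j\le\frac{u_j}{s_t}+\sum_ip_i^2(1-p_i)^j\le\tau_t:=\frac{2\min\{1,k/t\}}{s_t}.$$
Since $\sum_{t\le j<2t}1/j\le1$, the probe also has variance at most $\tau_t$.

Put $\sigma_t=\sqrt{t\tau_t}$ and $\sigma=\sum_t\sigma_t$. At level $t$, average $\lceil64\sigma\tau_t/(\sigma_t\varepsilon^2)\rceil$ probes, and add up the levels. The total variance is at most $\varepsilon^2/64$, so the random error exceeds $\varepsilon/2$ with probability at most $1/16$. The number of samples is $O(\sum_tt+\sigma^2/\varepsilon^2)$, and $\sum_tt=O(k/\varepsilon)$.

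Finally, $\sigma_t^2$ equals $2$ for $t\le s$, equals $2t/s$ for $s<t\le k$, and equals $2k/s$ for $t>k$. Hence
$$\sigma\lesssim\log(2s)+\sqrt{k/s}\,\log(1/\varepsilon),$$
which proves (a).

### Part (b)

Let $K$ be the least power of two with $K\ge k$. Treat the levels $t<K$ as above with $s=1$. Then $\sigma\lesssim\sqrt k$, so they cost $O(k/\varepsilon^2)$ samples.

For the remaining terms, draw a sample and let $W$ be the waiting time until its value recurs. Then $\Pr[W>j]=u_j$ and $\mathbb EW\le k$. The variable $\zeta=\sum_{K\le j<W}1/j$ has mean $\sum_{j\ge K}u_j/j$. Since $\zeta\le1+\ln_+(W/K)$ and $(\ln_+x)^2\le x$, we have $\mathbb E\zeta^2\le4$.

Average $O(\varepsilon^{-2})$ copies of $\zeta$, and abort if they use more than $Ck/\varepsilon^2$ samples, for a large constant $C$. Chebyshev's and Markov's inequalities finish the proof.

### Part (c)

Fix $\varepsilon$ and $\delta\in(0,1)$. We use $O(\delta k/\varepsilon^2)$ samples for all large $k$, which suffices because $\delta$ is arbitrary. By at most doubling $k$, assume it is prime.

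Estimate the terms with $j\le\delta k$ as in (a) with $s=1$, truncating the last level. This costs $O(\delta k/\varepsilon^2)$ samples.

For the other terms, define $\psi(x)=x\int_\delta^{8/\varepsilon}e^{-tx}\,dt/t$. Uniformly in $x\in[0,k]$,
$$x\sum_{\delta k<j\le8k/\varepsilon}\frac{(1-x/k)^j}j=\psi(x)+o(1).$$
Indeed, for bounded $x$ this is convergence of Riemann sums, and both the sum and $\psi$ are $O_{\delta,\varepsilon}(xe^{-\delta x})$. It therefore remains to estimate $k^{-1}\sum_i\psi(kp_i)$.

The functions $x^re^{-\delta x}$, $r=0,1,\dots$, span a dense subspace of $C_0[0,\infty)$. To see this, note that a finite signed measure annihilating them has a Laplace transform vanishing to all orders at $\delta$, and so is zero. Hence there is a finitely supported $\varphi$, independent of $k$, such that
$$|\mathbb E\varphi(\mathrm{Poisson}(\delta x))-\psi(x)|\le\varepsilon/16\quad\text{for all }x\ge0.$$

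Draw $\lceil\delta k\rceil$ fresh samples. Let $N_i$ be the count of symbol $i$, and put $\Phi=k^{-1}\sum_i\varphi(N_i)$. Uniformly in $p_i$,
$$\mathbb E\varphi(N_i)=\mathbb E\varphi(\mathrm{Poisson}(\delta kp_i))+o(1).$$
This is the Poisson limit when $kp_i$ is bounded, and both sides are uniformly small when $kp_i$ is large. One sample changes $\Phi$ by $O_{\delta,\varepsilon}(1/k)$, so the Efron–Stein inequality gives $\operatorname{Var}\Phi=o(1)$.

We estimate $\Phi$ from $R$ symbols $\beta_0+j\beta_1\bmod k$, for $1\le j\le R$, where $\beta_0,\beta_1$ are independent and uniform. These symbols are pairwise independent and uniform. For a suitable $R=O_{\delta,\varepsilon}(1)$, their average of $\varphi(N_i)$ is within $\varepsilon/16$ of $\Phi$ with probability $0.99$.

Each counter can be capped just above the support of $\varphi$. The memory is thus $O(\Lambda)+O_{\delta,\varepsilon}(1)$ bits, which is an absolute constant number of words for large $k$. The total error is at most $\varepsilon/2+\varepsilon/4+\varepsilon/8+o(1)<\varepsilon$ with probability above $2/3$. ∎

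## 8. What remains open

The polylogarithmic factors in Corollary 3 are not determined. In particular, we do not determine the memory needed to attain (1) within a constant factor when $\varepsilon$ is fixed. The lower bounds are for one pass, since the orthogonality in Theorem 5 relies on it.

## References

- [ABIS] J. Acharya, S. Bhadane, P. Indyk, Z. Sun. Estimating entropy of distributions in constant space. NeurIPS 2019.
- [AMN] A. Andoni, T. Malkin, N. Shekel Nosatzki. Two party distribution testing: communication and security. arXiv:1811.04065.
- [AMNW] M. Aliakbarpour, A. McGregor, J. Nelson, E. Waingarten. Estimation of entropy in constant space with improved sample complexity. NeurIPS 2022.
- [BZ] M. Braverman, O. Zamir. Optimality of frequency moment estimation. STOC 2025.
- [CDVV] S. Chan, I. Diakonikolas, G. Valiant, P. Valiant. Optimal algorithms for testing closeness of discrete distributions. SODA 2014.
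- [CY] C. Canonne, J. Q. Yang. Simpler distribution testing with little memory. SOSA 2024.
- [DGKR] I. Diakonikolas, T. Gouleakis, D. Kane, S. Rao. Communication and memory efficient testing of discrete distributions. COLT 2019.
- [DK] I. Diakonikolas, D. Kane. A new approach for testing properties of discrete distributions. FOCS 2016.
- [HLPS] U. Hadar, J. Liu, Y. Polyanskiy, O. Shayevitz. Communication complexity of estimating correlations. STOC 2019.
- [IMR] R. Impagliazzo, C. Moore, A. Russell. An entropic proof of Chang's inequality. SIAM J. Discrete Math., 2014.
- [JVHW] J. Jiao, K. Venkat, Y. Han, T. Weissman. Minimax estimation of functionals of discrete distributions. IEEE Trans. Inf. Theory, 2015.
- [LT] C. J. Lebeda, J. Tětek. Testing identity of distributions under Kolmogorov distance in polylogarithmic space. arXiv, October 2024.
- [LZ] S. Lovett, J. Zhang. Streaming lower bounds and asymmetric set-disjointness. arXiv:2301.05658.
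- [MS] S. Montgomery-Smith, T. Schürmann. Unbiased estimators for entropy and class number. arXiv, 2014.
- [OD] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [Pan] L. Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. IEEE Trans. Inf. Theory, 2008.
- [VV] G. Valiant, P. Valiant. The power of linear estimators. FOCS 2011.
- [WY] Y. Wu, P. Yang. Minimax rates of entropy estimation on large alphabets via best polynomial approximation. IEEE Trans. Inf. Theory, 2016.
- [Zh] Z. Zhang. Entropy estimation in Turing's perspective. Neural Computation, 2012.
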